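\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}

\begin{document}
\title{Hitting times for Latin squares, Steiner systems, and designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for all fixed $q>r\ge2$ and $\lambda\ge1$, and $n$ satisfying the divisibility conditions, the random $q$-uniform hypergraph process with high probability contains an $r$-$(n,q,\lambda)$ design as soon as every $r$-set is covered $\lambda$ times. The same holds for Latin squares, Latin hypercubes, mutually orthogonal Latin squares, and $1$-factorizations of complete graphs. In particular, the sharp threshold for Steiner triple systems and for Latin squares is $2\log n/n$. This confirms conjectures of Simkin, Sah--Sawhney--Simkin, and Kang--Kelly--K\"uhn--Methuku--Osthus.
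\end{abstract}
\maketitle

\section{Introduction}
For a finite set $\Omega$, let $\Omega_p$ be the random subset that keeps each element independently with probability $p$. Spanning structures often appear in $\Omega_p$ at the moment when the last local obstruction disappears. For perfect matchings in random hypergraphs (Shamir's problem), Johansson, Kahn and Vu \cite{JKV} found the order of the threshold, and Kahn \cite{Kahn23,Kahn22} found its asymptotics and the hitting time.

The order of a threshold can often be read off from a spread distribution. A random set $\mc D\subseteq\Omega$ is \emph{$\kappa$-spread} if $\mb P[T\subseteq\mc D]\le\kappa^{|T|}$ for all $T\subseteq\Omega$. The following theorem is due to Frankston, Kahn, Narayanan and Park; see also Park and Pham \cite{PP}.

\begin{thm}[\cite{FKNP}]\label{thm:FKNP}
There is an absolute constant $C$ such that if $\mc D\subseteq \Omega$ is $\kappa$-spread, $|\mc D|\le m$ always, and $p\ge C\kappa\log m$, then $\Omega_p$ contains a set in the support of $\mc D$ with probability tending to $1$ as $m\to\infty$.
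\end{thm}

An $r$-$(n,q,\lambda)$ design is a family of $q$-subsets of $[n]$ covering every $r$-subset exactly $\lambda$ times. Keevash \cite{K1} proved that designs exist for all large $n$ satisfying the divisibility conditions, and Glock, K\"uhn, Lo and Osthus \cite{GKLO} gave a second proof. Simkin \cite{Sim} conjectured that the threshold for containing an $r$-$(n,r+1,1)$ design is $\Theta(\log n/n)$. For Steiner triple systems and Latin squares, Sah, Sawhney and Simkin \cite{SSS} proved the upper bound $n^{-1+o(1)}$, and Kang, Kelly, K\"uhn, Methuku and Osthus \cite{KKKMO} improved it to $O(\log^2n/n)$. Jain and Pham \cite{JP} and Keevash \cite{K4} then obtained the correct order $\Theta(\log n/n)$, also for $1$-factorizations of complete graphs.

These results leave two problems. The first is the constant: a sharp threshold at $2\log n/n$ and a hitting time result are conjectured in \cite{SSS,KKKMO}. The second is the range of parameters. The proofs in \cite{KKKMO,JP,K4} rest on perfect matchings in regular bipartite graphs, and for other parameters even the exponent has been unknown (see the survey \cite{Pos}). Simkin \cite{Sim} obtained the bound $n^{-\Omega(1)}$ for $q=r+1$. Delcourt, Kelly and Postle \cite{DKP} obtained $n^{-(q-6)/2}$ for $r=2$, where the expected answer is $n^{-(q-2)}\log n$. The conjectures in \cite[Section~1.4]{KKKMO} predict a hitting time result for all designs and all Latin hypercubes.

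We settle both problems. Fix $q>r\ge2$ and $\lambda\ge1$, and let $V_1,\dots,V_q$ be one of the following:
\begin{enumerate}[(a)]
\item $V_1=\dots=V_q=[n]$;
\item pairwise disjoint sets of size $n$;
\item for $(q,r)=(3,2)$, the sets $V_1=V_2=[n]$ and a disjoint set $V_3$ of size $n-1$.
\end{enumerate}
A \emph{block} is a $q$-set $\{v_1,\dots,v_q\}$ with $v_i\in V_i$, and an \emph{edge} is an $r$-subset of a block. Let $K$ be the set of edges and $N=|K|$. Every edge lies in the same number $\Delta$ of blocks, namely $\binom{n-r}{q-r}$, $n^{q-r}$ and $n-1$ in the three cases. A \emph{$\lambda$-design} is a set of blocks covering every edge exactly $\lambda$ times. In case (b), $1$-designs are Latin hypercubes if $q=r+1$, and families of $q-2$ mutually orthogonal Latin squares if $r=2$. In case (c) they are proper $(n-1)$-edge-colorings of $K_n$. Call $n$ \emph{admissible} in case (a) if $\binom{q-i}{r-i}$ divides $\lambda\binom{n-i}{r-i}$ for $0\le i<r$, in case (b) always, and in case (c) if $\lambda n$ is even.

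\begin{thm}\label{thm:hitting}
Add the blocks one at a time in a uniformly random order, and stop as soon as every edge lies in at least $\lambda$ of them. As $n\to\infty$ through admissible values, with probability $1-o(1)$ the blocks added contain a $\lambda$-design.
\end{thm}

Thus $p=r\log n/\Delta$ is a sharp threshold for $\lambda$-designs. For $\lambda=1$ and $p=(\log N+x)/\Delta$, the usual Poisson approximation for the number of uncovered edges shows that a design is present with probability tending to $\exp(-\e^{-x})$. In particular, at $p=(2\log n+x)/n$ the limiting probabilities for a Steiner triple system, a Latin square and a $1$-factorization of $K_n$ are
\[
\exp(-\tfrac12\e^{-x}),\qquad \exp(-3\e^{-x}),\qquad \exp(-\tfrac32\e^{-x}).
\]
The last two are the probabilities that $K_{n,n}$ (with $n$ colors) and $K_n$ (with $n-1$ colors) can be properly edge-colored from lists containing each color independently with probability $p$.

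We deduce Theorem~\ref{thm:hitting} from a robust form of the next result, which for $(q,r)=(3,2)$ is due to \cite{JP,K4}.

\begin{thm}\label{thm:spread}
For $\lambda=1$ and all large admissible $n$, there is an $O_q(1/\Delta)$-spread distribution on $1$-designs.
\end{thm}

\subsection{Techniques}
A \emph{trade} is a pair of disjoint sets of blocks that decompose the same set of edges. Each vertex of a trade lies in at least two blocks on each side. It follows that for $q>2r$, a random hypergraph near the threshold contains no side of a bounded trade. Our absorbers are therefore global objects.

\medskip\paragraph{\bf Absorbers from entropy growth}
Sample linearly many cliques in a sparse random graph, and consider the family of subgraphs that they decompose. Its logarithmic size is at most linear, so one more sample usually enlarges it very little. A typical member thus remains decomposable when we add or remove a typical clique, \emph{even one that was not sampled}. Similar growth arguments are used for random subset sums \cite{ER} and for the homology of random complexes \cite{HKP}. We take as our absorber the union of two such members. The rest of the construction sees only this union, so the way it splits remains random when the leftover arrives.

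\medskip\paragraph{\bf Absorbing a constant fraction}
A bounded trade writes any leftover block as a signed sum of typical cliques, which lets us absorb one block. To absorb many, we combine several independent trades into a \emph{wheel}, a gadget with a cycle of states in which each forward step absorbs the block. Entropy shows that the wheels have many feasible joint states. The Sperner capacity bound for directed cycles \cite{Blo,CFGLS,Alon} then turns a constant fraction of them forward simultaneously. Polylogarithmically many absorbers remove the entire leftover.

\medskip\paragraph{\bf From spread to hitting times}
The blocks that arrive slightly before the hitting time, with a few more for the least covered edges, can cover everything outside a random set of edges of small constant density $\sigma$. Averaging over this set, the completion is $O(\sigma/\Delta)$-spread. Theorem~\ref{thm:FKNP} therefore finds it within a small fraction of the remaining time.

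\subsection{Related work and scope}
The use of a sparse random structure to improve spread goes back to the spread boosting of \cite{SSS}; see also \cite{DKP}. Our trade is a version of Keevash's clique exchange gadget \cite{K5}. We use Keevash's existence theorem and the nibble with reserves of Delcourt and Postle as black boxes. The parameters $q,r,\lambda$ are fixed throughout, and we do not address the sharp constant for random lists of a prescribed size.

\section{Preliminaries}
We assume that $n$ is large, and write $x\ll y$ if $x$ is sufficiently small in terms of $y$ and the constants chosen before it. Put $k=\binom qr$. A \emph{graph} is a subset of $K$, identified with its indicator vector. For a block $Q$, let $\partial Q$ be the graph of its $k$ edges, and for a set $S$ of blocks let $\partial S=\sum_{Q\in S}\partial Q$. We call $Q$ a \emph{clique} of $G$ if $\partial Q\subseteq G$. The set $S$ is a \emph{packing} if its blocks are edge-disjoint, and it \emph{decomposes} $G$ if $\partial S=G$. Two edges lie in $O(\Delta/n)$ common blocks. A graph is \emph{$\theta$-bounded} if every $(r-1)$-set lies in at most $\theta n$ of its edges, and a packing $S$ is $\theta$-bounded if $\partial S$ is.

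The \emph{type} of an edge $f$ is $(|f\cap V_i|)_{i\le q}$. A multigraph $G$ is \emph{divisible} if, for every block $Q$ and every $I\subseteq Q$, the vector counting by type the edges of $G$ that contain $I$ is an integer multiple of the same vector for $\partial Q$. Removing the edges of a block preserves divisibility, and $\lambda K$ is divisible if $n$ is admissible.

Fix a large constant $h_0=h_0(q)$. A graph $G$ is \emph{$(\rho,\zeta)$-typical} if, for each $i$ and each family $\mc F$ of at most $h_0$ sets of size $r-1$ that can be extended to edges by a vertex of $V_i$,
\[
|\{v\in V_i: f\cup\{v\}\in G\text{ for all }f\in\mc F\}|=(1\pm\zeta)\rho^{|\mc F|}n .
\]
By Chernoff's bound, $K_\rho$ is $(\rho,n^{-1/4})$-typical with probability $1-n^{-\omega(1)}$ if $\rho^{h_0}\ge n^{-1/10}$. All our typical graphs have densities in this range. Changing $G$ on a $\theta$-bounded graph adds at most $h_0\theta\rho^{-h_0}$ to $\zeta$. We count embeddings of small graphs in typical graphs by adding one vertex at a time. For example, every edge lies in $(1\pm O(\zeta+n^{-1/2}))\rho^{k-1}\Delta$ cliques.

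The next theorem is a case of \cite[Theorem~7.8]{K2}, as stated for typical hypergraphs in \cite[Section~3]{K3}.

\begin{thm}[Keevash]\label{thm:keevash}
If $h_0$ is large enough, every divisible $(\rho,\zeta)$-typical graph with $\rho\ge n^{-1/h_0}$ and $\zeta\le(\rho/2)^{h_0}$ has a decomposition.
\end{thm}

We need two forms of the nibble.

\begin{thm}[Kahn \cite{Kahn96}]\label{thm:kahn}
For all $k$ and $\nu>0$ there is $\gamma>0$ such that the following holds. If a $k$-uniform hypergraph has a fractional matching of total weight $W$ that puts weight at most $\gamma$ on each pair of vertices, then it has a matching of size at least $(1-\nu)W$.
\end{thm}

\begin{lem}\label{lem:cover}
For all $k$ and $\nu\in(0,1)$ there is $\gamma>0$ such that the following holds. Consider a $k$-uniform hypergraph on $A\sqcup B$ with codegrees at most $\gamma d$. Suppose that each vertex of $A$ lies in $(1\pm\gamma)d$ hyperedges inside $A$ and in at least $\nu d$ hyperedges whose other vertices are in $B$, and that each vertex of $B$ has degree at most $d/\nu$. Then some matching covers $A$.
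\end{lem}
\begin{proof}
Delcourt and Postle (\cite{DP1}; see \cite[Theorem~2.8]{DP2}) show that for some $\alpha=\alpha(k)>0$ and all large $D$, such a matching exists if the four quantities above are respectively at most $\sqrt D$, in $[D-\sqrt D,D]$, at least $D^{1-\alpha}$, and at most $D$. Take $\gamma\ll1/D\ll\nu$, and note that $d\ge1/\gamma$. Give weight $(D-\sqrt D/2)/d$ to the hyperedges inside $A$, and weight $\nu D/(2d)$ to those with exactly one vertex in $A$. By the Beck--Fiala theorem \cite{BF}, we can round the weights to $\{0,1\}$ while changing each of these degrees and codegrees by at most $k^2$. The resulting hypergraph satisfies their conditions.
\end{proof}

We write $\Ent$ for entropy and $\KL$ for relative entropy. Let $\nu$ be a distribution on a product of $t$ finite sets and let $\mu$ be a product distribution. Shearer's inequality says that if a random set $W$ contains each coordinate with probability at most $p$, then the marginals satisfy $\mb E_W\KL(\nu_W\|\mu_W)\le p\KL(\nu\|\mu)$. Marton's inequality \cite{Mar} says that the coordinate-by-coordinate maximal coupling of $\nu$ and $\mu$ has expected Hamming distance at most $\sqrt{t\KL(\nu\|\mu)/2}$.

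The following H\"older-type inequality lets us treat disjoint random graphs as nearly independent.

\begin{lem}\label{lem:holder}
Suppose that each edge independently joins at most one of $X_1,\dots,X_J$, joining each with probability $\rho\le1/(10J)$. Then $\mb E\prod_iF_i(X_i)\le\prod_i(\mb EF_i(X_i)^2)^{1/2}$ for all nonnegative functions $F_i$.
\end{lem}
\begin{proof}
Integrating out one edge at a time, we may assume that there is only one edge. By continuity and scaling, $F_i$ equals $1$ if the edge is not in $X_i$ and $1+y_i/\rho$ if it is, where $y_i\ge-\rho$. We must show that
\[
\Big(1+\sum_iy_i\Big)^2\le\prod_i(1+2y_i+y_i^2/\rho).
\]
A factor with $y_i<0$ is at least $\e^{2y_i}$. If the positive $y_i$ have sum $y$, their factors have product at least $1+2y+y^2/(J\rho)\ge1+2y+10y^2$. For $y\le1$ this is at least $\e^{2y}$, and the inequality follows. For $y>1$ the right side is at least $10\e^{-1/5}y^2\ge(1+y)^2$.
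\end{proof}

Finally, we need a robust form of the Sperner capacity bound for directed cycles \cite{Blo,CFGLS,Alon}. Given $\mc Y\subseteq\mb Z_h^I$ with $|I|=m$, call $y\in\mc Y$ \emph{$\eta$-mobile} if for every $I_0\subseteq I$ with $|I_0|\le\eta m$ there is $I'\subseteq I\setminus I_0$ with $|I'|>\eta m$ and $y+\mathbf 1_{I'}\in\mc Y$.

\begin{lem}\label{lem:sperner}
If $\eta\ll1/h\le1/2$ and $m\ge1$, then at most $\e^{-2\eta m}h^m$ points of $\mc Y$ are not $\eta$-mobile.
\end{lem}
\begin{proof}
Let $\Lambda=\sum_{i\le\eta m}\binom mi\le(\e/\eta)^{\eta m}$. Fix $I_0$, and let $\mc Y_0$ be the set of points for which $I_0$ witnesses failure. Join two points of $\mc Y_0$ if their difference, in either order, is a nonzero $0/1$ vector vanishing on $I_0$. Such a difference has at most $\eta m$ ones. Hence all degrees are at most $2\Lambda-2$, and there is an independent set of size at least $|\mc Y_0|/\Lambda^2$.

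Take the tensor product of $h\times h$ matrices with the identity in the coordinates of $I_0$ and the identity minus the cyclic shift in the others. It restricts to the identity matrix on the independent set, and its rank is $h^m(1-1/h)^{m-|I_0|}$. Summing over $I_0$, at most $\Lambda^3\e^{-(1-\eta)m/h}h^m\le\e^{-2\eta m}h^m$ points fail.
\end{proof}

\section{Proof of Theorem \ref{thm:spread}}
\subsection{The random coloring}\label{sec:coloring}
Fix constants $a\ll b\ll1/h_0$ depending only on $q$, and put
\[
\rho=n^{-a},\qquad\theta=n^{-b/2},\qquad\ell=\lceil\log^2n\rceil,\qquad J=\ell^2.
\]
Given $\sigma\in(0,1]$, choose $\sigma_0\ll\sigma_1\ll\sigma$. Color the edges independently as follows. An edge is \emph{white} with probability $1-\sigma$. It lies in $Y_0,Y_1,Y_2$ with probabilities $\sigma_0,\sigma_1,n^{-b}$ respectively, and in each of $X_1,\dots,X_J$ with probability $\rho$. With the remaining probability $\sigma'\ge\sigma/2$ it lies in $X_0$.

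\begin{definition}
A graph is \emph{suitable} if it is divisible, has no white edge, contains $X_1\cup\dots\cup X_J$, and contains all but at most $\sqrt n$ edges of $X_0\cup Y_1\cup Y_2$.
\end{definition}

\begin{thm}\label{thm:completion}
There is $C=C(q)$ such that the following holds for each fixed $\sigma\in(0,1]$ and all large $n$. Let $G$ be a graph determined by the coloring that is suitable with probability at least $9/10$. On an extension of the probability space, there are a random set $\mc D$ of blocks and an event $\mc E$ with $\mb P[\mc E]\ge1/2$ such that, on $\mc E$, the graph $G$ is suitable and $\mc D$ decomposes it, and
\[
\mb P[\mc E\text{ and }T\subseteq\mc D]\le(C\sigma/\Delta)^{|T|}\quad\text{for every set $T$ of blocks.}
\]
\end{thm}

Theorem~\ref{thm:spread} follows by taking $\sigma=1$ and $G=K$, and conditioning on $\mc E$. The rest of this section proves Theorem~\ref{thm:completion}.

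\subsection{A trade}
\begin{lem}\label{lem:trade}
On some $q$-partite vertex set there are a block $Q_0$ and disjoint packings $T^+,T^-$ with $\partial T^+=\partial Q_0+\partial T^-$ and the following properties. Exactly $k$ members of $T^+$, called \emph{petals}, meet $Q_0$ in $r$ vertices. All other members of $T^+\cup T^-$ meet it in fewer. The petals are disjoint outside $Q_0$. For each petal $Q$, every edge of $\partial T^-$ inside $Q_0\cup Q$ lies in $Q$.
\end{lem}
\begin{proof}
Take a prime $p>q$, and view polynomials over $\mb F_p$ as blocks in $[q]\times\mb F_p$ via their graphs. Let $\mc P^-$ consist of the polynomials of degree less than $r$, and $\mc P^+$ of the monic polynomials of degree $r$. By interpolation, each family decomposes the complete $q$-partite $r$-graph. Let $Q_0$ be the zero polynomial. Members of $\mc P^+$ meet $Q_0$ in at most $r$ vertices. Start with $T^+=\mc P^+$ and $T^-=\mc P^-\setminus\{Q_0\}$.

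For each edge $f$ of $Q_0$, let $Q_f\in\mc P^+$ be the block containing $f$. Attach a new copy of this configuration by identifying its zero polynomial with $Q_f$. In $T^+$, replace $Q_f$ by the new copy of $\mc P^+$, and add the nonzero members of the new copy of $\mc P^-$ to $T^-$. The petal at $f$ now consists of $f$ and new vertices. Every edge at a new vertex lies in its own copy, and that copy meets $Q_0$ only in $f$. The stated properties follow.
\end{proof}

Put $\Gamma=\partial T^-$ and $g=|\Gamma|$. We may assume that $h_0$ is large in terms of this configuration. A \emph{copy in $X$ rooted at $Q$} is an injection $\phi$ that maps the $i$th part into $V_i$, $Q_0$ onto $Q$, and $\Gamma$ into $X$. Let $\phi_Q$ be a uniformly random such copy.

\begin{lem}\label{lem:load}
Let $X$ be $(\rho_*,o(1))$-typical with set of cliques $\mc K$. Let $W$ be an edge of $\Gamma$ or a non-petal member of $T^+\cup T^-$. With implicit constants depending only on $q$:
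\begin{enumerate}[(i)]
\item If $Q$ is a uniformly random block, then $\phi_Q(W)$ takes any given value with probability $O(1/|X|)$ if $W$ is an edge, and $O(1/|\mc K|)$ otherwise.
\item For fixed $Q$, a given petal is mapped to a given block with probability $O(\rho_*^{1-k}/\Delta)$. A given set of $j$ vertices outside $Q_0$ is mapped to a given set with probability $O(\rho_*^{-g}n^{-j})$.
\item If $S$ is a $\theta_*$-bounded packing, then $\sum_{Q\in S}\mb P[\phi_Q(W)=W']=O(\theta_*\rho_*^{-g}n^{r-|W|})$ for every $W'$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that the configuration has $v$ vertices. Each block is the root of $\Theta(\rho_*^gn^{v-q})$ copies. If $u$ vertices spanning $g'$ edges of $\Gamma$ have prescribed images, there are $O(\rho_*^{g-g'}n^{v-u})$ ways to embed the rest. This gives (i) and (ii), since $Q_0$ and a petal together span exactly $k-1$ edges of $\Gamma$. For (iii), let $j=|W\cap Q_0|\le r-1$. Only $O(\theta_*n^{r-j})$ blocks of $S$ contain $j$ vertices of $W'$, and by (ii) each contributes $O(\rho_*^{-g}n^{j-|W|})$.
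\end{proof}

\subsection{A spread nibble}
We analyze a random greedy packing with the usual equalizing deletions. The constant in the spread must not depend on how small the leftover is.

\begin{lem}\label{lem:nibble}
There is $C=C(q)$ such that the following holds for fixed $\beta\in(0,1/3]$ and $c=\beta/(30k)$. Let $w$ assign weights in $[0,\sqrt n/\Delta]$ to the cliques of a graph $G$, with total weight $1\pm n^{-\beta}$ at each edge of $G$. Then there is a random packing $M$ of cliques of $G$ such that $L=G\setminus\partial M$ is $n^{-c}$-bounded and, for all sets $T$ of cliques and $A$ of edges,
\[
\mb P[T\subseteq M,\ A\subseteq L]\le n^{-c|A|}\prod_{Q\in T}Cw(Q).
\]
\end{lem}
\begin{proof}
Let $\xi=n^{-\beta/4}$ and $t^*=\beta\log n/(10k)$. We run a process on the time interval $[0,t^*]$. Let $G_t$ be the set of edges alive at time $t$, with $G_0=G$. Let $\mc Q_t(f)$ be the set of cliques through $f\in G$ whose other edges lie in $G_t$. For integers $0\le i\le t$, put
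\[
d_t(f)=\e^{(k-1)t}\sum_{Q\in\mc Q_t(f)}w(Q),\qquad
d_{i,t}(f)=\e^{(k-1)i+t-i}\sum_{Q\in\mc Q_i(f)}w(Q)\,|(\partial Q\setminus\{f\})\cap G_t|.
\]
Each clique $Q$ of $G_t$ joins $M$ at rate $(1-\xi)\e^{(k-1)t}w(Q)$, which kills its edges. Each $f\in G_t$ is \emph{discarded}, that is, killed on its own, at rate $1-(1-\xi)d_t(f)$. We abort if ever $|d_t(f)-1|>\xi$ or $d_{i,t}(f)>k$. Until then, the discard rates lie in $[0,2\xi]$ and every live edge dies at rate exactly $1$.

Each pair of edges has weight at most $n^{-\beta}$, so two given edges die together at rate at most $n^{-0.9\beta}$. Hence $d_t(f)$ has drift $O(n^{-0.9\beta})$, while $d_{i,t}(f)$ is a martingale starting at $(k-1)d_i(f)$. Both have jumps $O(n^{-0.9\beta})$ and predictable quadratic variation $O(n^{-0.9\beta}\log n)$. By Freedman's martingale inequality and a union bound, we abort with probability $o(1)$.

Fix a packing $T$ and a set $A$ disjoint from $\partial T$. Prescribe the time at which each block of $T$ is chosen. For each edge of $A$, prescribe either the time at which it is discarded, or that it survives, in which case we assign it the time $t^*$. Let $t_0=k+\log(4k^2)$. Let $W_t$ consist of those edges of $\partial T$, and those surviving edges of $A$, whose time exceeds $t+t_0$.

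If the process follows the prescription without aborting, then $W_t\subseteq G_{t+t_0}$. So at time $t$, the cliques containing a given $f\in W_t$ and a second edge of $W_t$ have total rate at most
\[
\e^{k-t_0}d_{\lfloor t\rfloor,t+t_0}(f)\le1/(4k).
\]
The transitions that kill an edge of $W_t$, none of which may occur at time $t$, thus have total rate at least $(1-1/(4k))|W_t|$. Integrating over the prescriptions,
\[
\mb P[\text{no abort},\ T\subseteq M,\ A\subseteq L]\le\big(2\xi t^*+\e^{-(t^*-t_0)/2}\big)^{|A|}\prod_{Q\in T}w(Q)\int_0^\infty\e^{(k-1)t-(k-1/4)(t-t_0)}\,dt .
\]
The integral depends only on $k$, and the bracket is $O(n^{-3c/2})$. A union bound over sets of $\lceil n^{1-c}\rceil$ edges through an $(r-1)$-set shows that $L$ is $n^{-c}$-bounded with probability $1-o(1)$. Finally, condition on this event and on not aborting.
\end{proof}

\subsection{The building block}
The next proposition is the main step. The graph $U$ is the absorber. The rest of the construction will know $U$, but not the data $\omega$ from which it was made.

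\begin{proposition}\label{prop:absorber}
There is $c_0=c_0(q)>0$ such that the following holds. Given $X\sim K_\rho$, we can sample data $\omega$, which determine a graph $U\subseteq X$ and a set $\mc R$ of cliques of $X$, with these properties.
\begin{enumerate}[({A}1)]
\item The set $\mc R$ contains a decomposition of $U$. Given $X$, it is $O_q(\rho^{1-k}/\Delta)$-spread.
\item There is a set $\mc G$ of blocks, determined by $(X,U)$, with $\mb P[Q\in\mc G]\ge c_0$ for every block $Q$.
\item Fix $(X,U)$ and a $\theta$-bounded packing $S\subseteq\mc G$ with $\partial S\cap U=\emptyset$. Using $\omega$ and fresh randomness, we can choose $S'\subseteq S$ and a set $\mc N$ of blocks such that $\mc R\cup\mc N$ contains a decomposition of $U\cup\partial S'$, $\mb E[|S'|\mid X,U]\ge c_0|S|$, and for every set $T$ of blocks,
\[
\mb P[T\subseteq\mc N\mid X,\omega]\le\prod_{Q\in T}\frac{n^{b/4}}{\Delta}\big(\theta+\mathbf 1[\partial Q\cap\partial S\ne\emptyset]\big).
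\]
\end{enumerate}
\end{proposition}

Choose constants $1/D\ll\delta\ll1/R\ll\eta\ll1/q$. In this subsection, implicit constants do not depend on them. If $X$ is not $(\rho,n^{-1/4})$-typical, let $U,\mc R,\mc G$ be empty. Otherwise fix $X$, let $\mc K$ be its set of cliques, and put $x=|X|$ and $t=\lfloor\delta x\rfloor$.

\medskip\paragraph{\bf The construction}
Sample $P=(P_1,\dots,P_t)$ and $H_1,H_2,\dots$ independently and uniformly from $\mc K$. Let $F=\bigcup_l\partial P_l$, and let $P^\circ$ consist of the $P_l$ that share no edge with any other term of $P$. Let $\mc V_s$ be the set of \emph{states} $\chi:X\to\{0,1,2\}$ such that
\begin{itemize}
\item $\chi=2$ on $\partial P^\circ$ and $\chi=0$ on $F\setminus\partial P^\circ$;
\item both $\chi^{-1}(1)$ and $\chi^{-1}(2)\setminus F$ can be decomposed using cliques among $H_1,\dots,H_s$.
\end{itemize}
These sets are nonempty, increase with $s$, and have size at most $3^x$. So there is a least $s\in[Dx,2Dx)$ with
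\begin{equation}\label{eq:growth}
\mb E\log|\mc V_{s+1}|-\mb E\log|\mc V_s|\le(\log3)/D.
\end{equation}
Put $H=(H_1,\dots,H_s)$ and $\mc V=\mc V_s$. Choose $\chi\in\mc V$ uniformly, let $U=\chi^{-1}(\{1,2\})$, and let $\mc R$ be the set of cliques appearing in $H$ or $P$. Then (A1) holds, since $\mc R$ is $((s+t)/|\mc K|)$-spread.

\begin{lem}\label{lem:many}
We have $\mb E\log|\mc V|\ge(x-kt)\log3-\delta^2x$.
\end{lem}
\begin{proof}
It suffices to use only the first $Dx$ samples $H_l$. Let $\chi_0$ be uniformly random on $X\setminus F$ and take the prescribed values on $F$. Fix $i\in\{1,2\}$ and let $B=\chi_0^{-1}(i)\setminus F$. Any $j=O(1)$ given edges of $X$ all lie in $B$ with probability $\pi^j+o(1)$, where $\pi=\e^{-k\delta}/3$. Let $d=kD\pi^{k-1}$. The expected number of samples inside $B$ is $(1+o(1))d\pi x/k$.

Condition on one sample lying inside $B$. The number of other samples inside $B$ through a given edge of it has mean and variance $d+o(1)$. With probability $1-o(1)$, no other sample shares two edges with it. By Chebyshev's inequality, with probability $1-O(d^{-1/3})$ it has the latter property and each of its edges lies in at most $d+2d^{2/3}$ samples inside $B$. Give all such samples weight $1/(d+2d^{2/3})$. By Theorem~\ref{thm:kahn}, there is a packing of samples inside $B$ that misses at most $\delta^3x$ of its edges in expectation.

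Do this for $i=1,2$, and change the values on the missed edges to $0$. We obtain a member of $\mc V$ at expected Hamming distance at most $2\delta^3x$ from $\chi_0$. Therefore
\[
(x-kt)\log3\le\Ent(\chi_0\mid H,P)\le\mb E\log|\mc V|+O(\delta^3\log(1/\delta))x.\qedhere
\]
\end{proof}

In particular, $\chi$ has relative entropy $O(\delta x)$ with respect to the uniform distribution on $\{0,1,2\}^X$. Shearer's and Pinsker's inequalities give the following.
\begin{enumerate}
\item[(U)] Let $W\subseteq X$ be random, independent of $\chi$, and contain each edge with probability $O(1/x)$. Then, on average over $W$, the law of $\chi|_W$ is within total variation distance $O(\sqrt\delta)$ of uniform.
\end{enumerate}
Say that $\chi\in\mc V$ is \emph{stuck} at $Q\in\mc K$ if $\chi$ is constant on $\partial Q$, but changing this constant to some other value gives a function outside $\mc V$.

\begin{lem}\label{lem:stuck}
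For an independent uniform $Q\in\mc K$, the probability that $\chi$ is stuck at $Q$ is $O(\sqrt\delta)$.
\end{lem}
\begin{proof}
Take $Q=H_{s+1}$. It meets $F$ with probability $O(\delta)$. Suppose that it does not, and let $u$ be the proportion of states in $\mc V$ that vanish on $\partial Q$ and are stuck at $Q$. Each of them gives a different member of $\mc V_{s+1}\setminus\mc V_s$, so $|\mc V_{s+1}|\ge(1+u)|\mc V_s|$. By \eqref{eq:growth}, the probability that $\chi$ vanishes on $\partial Q$ and is stuck there is $O(\delta+1/D)$.

The states that are constant on $\partial Q$ and not stuck come in triples, one for each value. By (U), each constant value has probability $3^{-k}\pm O(\sqrt\delta)$. Subtracting, the probability of being stuck with value $1$ or $2$ is also $O(\sqrt\delta)$.
\end{proof}

We next show that, given $(H,\chi)$, the sequence $P$ still looks like a random sample. Let $\mc K_2$ be the set of cliques on which $\chi=2$. Define a distribution on $\mc K$ by
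\[
\mu(Q)=\frac{3^k\mathbf 1[Q\in\mc K_2]+\delta}{z|\mc K|},\qquad z=\frac{3^k|\mc K_2|}{|\mc K|}+\delta .
\]
Note that $\mu\ge1/(2|\mc K|)$ on $\mc K_2$. Given $(H,\chi)$, apply Marton's coupling to $P$ and a sequence $\widetilde P$ with law $\mu^{\otimes t}$. The data $\omega$ are $(H,P,\chi,\widetilde P)$. Define
\[
\psi(Q)=\frac1t\sum_{l=1}^t\mb P[P_l\ne\widetilde P_l\mid H,\chi,\ \widetilde P_l=Q]\quad\text{for }Q\in\mc K_2,
\]
and $\psi(Q)=0$ for other cliques.

\begin{lem}\label{lem:pool}
For an independent uniform $Q\in\mc K$, we have $\mb E\psi(Q)=O(\delta^{1/4})$.
\end{lem}
\begin{proof}
By (U), $\mb E\log z\le\log\mb Ez=O(\sqrt\delta)$. Each $P_l$ lies in $P^\circ\subseteq\mc K_2$ with probability $1-O(\delta)$, so
\[
\mb E\log(|\mc K|\mu(P_l))\ge k\log3-O(\sqrt\delta).
\]
By Lemma~\ref{lem:many}, the mutual information between $P$ and $(H,\chi)$ is
\[
\Ent(\chi\mid H)-\Ent(\chi\mid H,P)\le kt\log3+\delta^2x.
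\]
The expected relative entropy of the conditional law of $P$ with respect to $\mu^{\otimes t}$ equals this mutual information minus $\sum_l\mb E\log(|\mc K|\mu(P_l))$. It is therefore $O(\sqrt\delta\,t)$. By Marton's inequality, $\mb E\sum_Q\mu(Q)\psi(Q)=O(\delta^{1/4})$, and the lower bound on $\mu$ finishes the proof.
\end{proof}

\paragraph{\bf Wheels}
Let $Z_0\subseteq\Gamma$ consist of the edges of the petals that are not edges of $Q_0$. Let $Z_1,\dots,Z_{h-1}$ be the edge sets of the non-petal members of $T^+\cup T^-$. We call these sets \emph{moves} and index them by $\mb Z_h$. A move is \emph{negative} if it comes from $T^-$, and \emph{positive} otherwise. Each edge of $\Gamma$ lies in exactly one move of each sign.

Define $\gamma_j:\Gamma\to\{1,2\}$ by setting $\gamma_j(f)=1$ exactly when the first of $Z_j,Z_{j+1},\dots$ to contain $f$ is positive. Then $\gamma_{j+1}$ is obtained from $\gamma_j$ by changing $Z_j$ from $1$ to $2$ if it is positive, and from $2$ to $1$ if it is negative.

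A \emph{wheel} at a block $Q$ is a family $(\phi_i)_{i\in\mb Z_h}$ of copies in $X$ rooted at $Q$, called its \emph{rows}. In a \emph{random wheel}, the rows are independent copies of $\phi_Q$. The wheel has \emph{phase} $y\in\mb Z_h$ if $\chi\circ\phi_i=\gamma_{y+i}$ on $\Gamma$ for all $i$. It has at most one phase, since moves of the same sign are disjoint. If the rows are edge-disjoint, we can change the phase to any other value without changing $\chi$ elsewhere. This does not change $U$. A wheel is \emph{jammed} if its rows are edge-disjoint, it has a phase, and some change of phase gives a function outside $\mc V$.

\begin{lem}\label{lem:wheel}
An independent random wheel at a uniformly random block has a phase with probability at least $3^{-hg}-O(\sqrt\delta)$, and is jammed with probability $O(\sqrt\delta)$.
\end{lem}
\begin{proof}
The rows are edge-disjoint with probability $1-o(1)$, so the first claim follows from (U) and Lemma~\ref{lem:load}(i).

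For the second, note that $\gamma_1,\gamma_2,\dots,\gamma_h=\gamma_0$ are joined in a path by the moves $Z_1,\dots,Z_{h-1}$. Hence any given change of phase can be made by a fixed sequence of at most $h^2$ steps, each changing a constant value on one clique $\phi_i(Z_j)$ with $j\ne0$. Fix the wheel and the two phases. The map from $\chi$ to any given term of this sequence is injective, and $\chi$ is uniform on $\mc V$. So the probability that the sequence first leaves $\mc V$ at a given step is at most the probability that $\chi$ is stuck at the corresponding clique. Now apply Lemmas~\ref{lem:load}(i) and~\ref{lem:stuck}.
\end{proof}

For a block $Q$, take an independent random wheel $(\phi_i)$ at $Q$ and define
\[
\Phi(Q)=\mb E\Big[\frac{\eta^2}2\mathbf 1[\text{it has a phase}]-\mathbf 1[\text{it is jammed}]-R^2\sum_{Q'\in T^-}\psi(\phi_0(Q'))\ \Big|\ X,U\Big]-\frac{3h}R .
\]
Let $c_0=\eta^23^{-hg}/12$ and $\mc G=\{Q:\Phi(Q)\ge c_0\}$. By Lemmas~\ref{lem:load}(i), \ref{lem:pool} and~\ref{lem:wheel}, the average of $\Phi(Q)$ over $Q$ and $U$ is at least $3c_0$. As $\Phi\le1$, a uniformly random block lies in $\mc G$ with probability at least $2c_0$ for each typical $X$. The whole construction commutes with the vertex permutations that preserve each $V_i$, and these act transitively on blocks. This proves (A2).

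\begin{proof}[Proof of (A3)]
Fix $(X,U)$ and $S$. All probabilities below are conditional on $(X,U)$.

\textbf{Step 1: many wheels can turn.}
First consider random wheels at the blocks of $S$ that are independent of each other and of $\omega$. Call a wheel \emph{isolated} if each of its rows is edge-disjoint from all other rows of all wheels. By Lemma~\ref{lem:load}(iii), each wheel is isolated with probability $1-O(\theta\rho^{-g})=1-o(1)$. Let $I\subseteq S$ index the isolated wheels that have a phase, let $m=|I|$, and let $m'$ be the number of jammed wheels.

Condition on $H$, $P$, the wheels, $I$, and the values of $\chi$ outside the wheels in $I$. The vector $y$ of phases is then uniform on the set $\mc Y\subseteq\mb Z_h^I$ of vectors that give a state in $\mc V$. If wheel $Q$ is not jammed, then $y_Q$ is uniform on $\mb Z_h$ given the other coordinates. Since $\Ent(y)\ge\sum_Q\Ent(y_Q\mid y_{I\setminus\{Q\}})$, the deficit $\Theta=\log(h^m/|\mc Y|)$ is at most $\log h$ times the conditional expectation of $m'$.

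If $m\ge1$ and $\Theta\le\eta m$, then by Lemma~\ref{lem:sperner} the vector $y$ is $\eta$-mobile with probability at least $1-\e^{-\eta}\ge\eta/2$. So in every case, $m$ times this probability is at least $(\eta m-\Theta)/2$.

Let $\mc A$ be the following event. For every $I_0\subseteq I$ with $|I_0|\le\eta m$, there is $S'\subseteq I\setminus I_0$ with $|S'|>\eta m$ such that increasing the phases in $S'$ by one gives a function $\chi'$ for which $(\chi')^{-1}(1)$ can be decomposed using $H$. Mobility implies $\mc A$, so
\begin{equation}\label{eq:turn}
\eta\,\mb E[m\mathbf 1_{\mc A}]\ge\frac{\eta^2}2\mb Em-\mb Em'.
\end{equation}
This inequality involves only the joint law of $H$, $\chi$ and the wheels.

\textbf{Step 2: placing the negative moves in $P$.}
We now sample the wheels differently, keeping that joint law. Given $\omega$, first sample independently for each $Q\in S$ the phase of its wheel (or the outcome ``no phase''), with the distribution it has for a random wheel. \emph{Retain} $Q$ if it has a phase $y_Q$ and this value had probability at least $1/R$. Sample the other wheels from their conditional laws.

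Given the phases, the rows of the retained wheels must be independent, and each must have a certain law with density at most $R$ relative to $\phi_Q$. Call $Z_{y_Q+i}$ the \emph{current move} of row $i$. Each move is current in exactly one row of the wheel. Sample the rows whose current move is positive using fresh randomness.

For each remaining row $j=(Q,i)$, let $\pi_j$ be the required law of the clique $\phi_i(Z_{y_Q+i})$. It is supported on $\mc K_2$. Independently label each index $l\le t$ with at most one row, choosing $j$ with probability
\[
\frac{R\,\pi_j(\widetilde P_l)}{t\,\mu(\widetilde P_l)} .
\]
These probabilities have sum $o(1)$. Indeed, $\sum_j\pi_j=O(R\theta\rho^{-g}/\Delta)$ by Lemma~\ref{lem:load}(iii), while $t\mu=\Omega(\delta/\Delta)$ on $\mc K_2$.

Given $H$, $\chi$ and the phases, the labels are independent and each equals $j$ with probability $R/t$. Given also the labels, the $\widetilde P_l$ are independent, and those labeled $j$ have law $\pi_j$. For row $j$, use the first $\widetilde P_l$ labeled $j$, or a fresh sample from $\pi_j$ if there is none. Complete the row from its conditional law. The wheels now have the required distribution.

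Row $j$ \emph{succeeds} if it uses some $\widetilde P_l$ equal to $P_l$. This clique lies in $P^\circ$, because $\chi$ vanishes on the other terms of $P$. The probability of failure is at most $\e^{-R}+R\sum_{Q'}\pi_j(Q')\psi(Q')$. Let $I_0$ consist of the $Q\in I$ that are not retained or have a failing row. Then
\begin{equation}\label{eq:fail}
\mb E|I_0|\le\sum_{Q\in S}\Big(\frac{2h}R+R^2\sum_{Q'\in T^-}\mb E\psi(\phi_Q(Q'))\Big),
\end{equation}
where $\phi_Q$ is independent of $\omega$.

\textbf{Step 3: absorption.}
If $\mc A$ holds and $|I_0|\le\eta m$, take $S'$ and $\chi'$ from the definition of $\mc A$. Otherwise let $S'=\emptyset$ and $\chi'=\chi$. Always $|S'|\ge\eta m\mathbf 1_{\mc A}-|I_0|$. By \eqref{eq:turn}, \eqref{eq:fail} and the bound on non-isolated wheels,
\[
\mb E|S'|\ge\sum_{Q\in S}\Phi(Q)\ge c_0|S|.
\]
For a retained $Q$, let $\mc N_Q$ and $\mc P_Q$ be the images of the blocks making up the positive and negative current moves of its wheel. Here $Z_0$ contributes the $k$ petals. Increasing the phase adds $\partial Q-\partial\mc N_Q+\partial\mc P_Q$ to $\chi^{-1}(1)$. For $Q\in S'$, the sets $\mc P_Q$ are disjoint subsets of $P^\circ$. Therefore
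\[
U+\partial S'=(\chi')^{-1}(1)+\big(\chi^{-1}(2)\setminus F\big)+\partial\Big(P^\circ\setminus\bigcup_{Q\in S'}\mc P_Q\Big)+\sum_{Q\in S'}\partial\mc N_Q .
\]
The first two terms can be decomposed using $H$. Letting $\mc N$ be the union of $\mc N_Q$ over all retained $Q$, we obtain a decomposition inside $\mc R\cup\mc N$.

Finally, given $\omega$ and the phases, the rows that define $\mc N$ are independent and have density at most $R$. A row whose current move is not $Z_0$ supplies one block. By Lemma~\ref{lem:load}(iii), such rows supply a given block $O(R\theta\rho^{-g}/\Delta)$ times in expectation. A given block can be a petal for at most $k$ roots, and only if it has an edge in $\partial S$. By Lemma~\ref{lem:load}(ii), one row supplies $j$ given petals with probability $O(R\rho^{-g}\Delta^{-j})$. Since $R\rho^{-g}=o(n^{b/4})$, summing over the assignments of the blocks of $T$ to rows proves the bound in (A3).
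\end{proof}

\subsection{Putting everything together}
\begin{proof}[Proof of Theorem \ref{thm:completion}]
Given the coloring, apply Proposition~\ref{prop:absorber} independently to $X_1,\dots,X_J$, obtaining $\omega_i,U_i,\mc R_i,\mc G_i$. Divide the indices into $\ell$ batches of size $\ell$. Apply Lemma~\ref{lem:holder} to the functions $\mb P[Q\notin\mc G_i\mid X_i]$. It shows that a given block misses every $\mc G_i$ of a given batch with probability at most $(1-c_0)^{\ell/2}$. So with probability $9/10-o(1)$, the graph $G$ is suitable, the non-white classes are typical with error $n^{-1/4}$, and in every batch every block lies in some $\mc G_i$. We stop if any of this fails.

\textbf{Step 1: a fractional decomposition.}
Let $c_1=1/(180k)$. Apply Lemma~\ref{lem:nibble}, with uniform weights and $\beta=1/6$, to $X_0\cap G$ and to $Y_2\cap G$. This gives decomposable subgraphs $X_0^*$ and $Y_2^*$ that differ from $X_0$ and $Y_2$ on $O(n^{-c_1})$-bounded graphs. The graph
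\[
G_1=G\setminus(X_0^*\cup Y_2^*\cup U_1\cup\dots\cup U_J)
\]
is divisible and differs from $Y_1$ on an $O(\sigma_0)$-bounded graph. By Theorem~\ref{thm:keevash} it has a decomposition $S_1$, which is $O(\sigma_1)$-bounded. Using copies in $X_0^*$, put
\[
w=\frac{\mathbf 1[\text{clique of }X_0^*]}{(\sigma')^{k-1}\Delta}+\sum_{Q\in S_1}\mb E\big[\mathbf 1_{\phi_Q(T^+)}-\mathbf 1_{\phi_Q(T^-)}\big].
\]
The term for $Q$ has total weight $1$ at the edges of $Q$ and $0$ at all other edges. So $w$ has total weight $1\pm O(n^{-c_1})$ at each edge of $X_0^*\cup G_1$. By Lemma~\ref{lem:load}(iii) and $\sigma_1\ll\sigma$, the sum changes the weight of each clique of $X_0^*$ by at most $1/\Delta$. Any other block can receive weight only as a petal, for a single root. By Lemma~\ref{lem:load}(ii), we conclude that $0\le w=O_q(\sigma^{1-k}/\Delta)$.

\textbf{Step 2: a sparse leftover.}
Apply Lemma~\ref{lem:nibble} to $X_0^*\cup G_1$ and $w$, with $\beta=c_1/2$. We obtain a packing $M$ with an $n^{-c_2}$-bounded leftover $L$, where $c_2=c_1/(60k)$. The graph $L\cup Y_2^*$ is divisible and $(n^{-b},n^{-c_2/2})$-typical. By Theorem~\ref{thm:keevash} it has a decomposition $S$, which is $\theta$-bounded.

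\textbf{Step 3: absorption.}
Process the batches in order. In each batch, assign every remaining block of $S$ to the first index $i$ for which it lies in $\mc G_i$. Apply (A3) at each index to the blocks assigned to it, obtaining $S_i'$ and $\mc N_i$, and remove $S_i'$ from $S$.

Before index $i$ is processed, we have used $\omega_i$ only through $U_i$. Given everything used so far, $\omega_i$ therefore has its conditional law given $(X_i,U_i)$. So each batch multiplies the expected number of remaining blocks by at most $1-c_0$, and with probability $1-o(1)$ none remain at the end. Let $\mc E$ be the event that we reach this point with no blocks remaining. On $\mc E$, let $\mc D$ consist of $M$ and the decompositions of the graphs $U_i\cup\partial S_i'$. Then $\mc D$ decomposes $G$.

\textbf{Step 4: spread.}
We may assume that $T$ is a packing. Each block of $\mc D$ lies in $M$, in some $\mc R_i$, or in some $\mc N_i$. Sum over these possibilities for each $Q\in T$, expand the product in (A3), and use $\partial S\subseteq Y_2\cup L$. Then integrate out, in order, the sets $\mc N_J,\dots,\mc N_1$, the packing $M$, the data $\omega_i$, and the coloring. The colors of the edges of different blocks of $T$ are independent. So each $Q\in T$ contributes the sum of the following factors.
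\begin{itemize}
\item If $Q\in M$, it has no white edge. This gives $\sigma^k\cdot O_q(\sigma^{1-k}/\Delta)$.
\item If $Q\in\mc R_i$, all its edges lie in $X_i$. This gives $J\rho^k\cdot O_q(\rho^{1-k}/\Delta)$.
\item If $Q\in\mc N_i$, then (A3) and Lemma~\ref{lem:nibble} give $Jn^{b/4}(\theta+kn^{-b}+kn^{-c_2})/\Delta$.
\end{itemize}
The first factor is $O_q(\sigma/\Delta)$ and the other two are $o(1/\Delta)$.
\end{proof}

\section{Proof of Theorem \ref{thm:hitting}}
Give the blocks independent uniform arrival times in $[0,1]$, and let $\mc H(p)$ consist of those that arrive by time $p$. Let $\tau$ be the first time at which every edge lies in $\lambda$ blocks. Choose $\sigma\ll\eps\ll a$, and put
\[
p^*=\log N/\Delta,\qquad\mc H_0=\mc H((1-2\eps)p^*),\qquad\mc H^+=\mc H(2p^*).
\]
Standard first and second moment estimates show that the following hold with probability $1-o(1)$. We have $(1-\eps)p^*<\tau<2p^*$; every edge lies in at most $10\log N$ blocks of $\mc H^+$; and every two edges lie in at most $C_0=2r+1$ common blocks of $\mc H^+$.

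Call an edge \emph{deficient} if it lies in fewer than $\lambda$ blocks of $\mc H_0$. Call a block \emph{early} if it lies in $\mc H_0$ or is among the first $\lambda$ blocks to arrive at some edge. Color the edges as in Section~\ref{sec:coloring}, independently of the arrival times.

\begin{lem}\label{lem:first}
With probability $1-o(1)$, there is a set $\mc M$ of early blocks such that $G=\lambda K-\partial\mc M$ is a suitable graph, $G$ has no deficient edge, and no member of $\mc M$ is a clique of $G$.
\end{lem}
\begin{proof}
By Chernoff's bound, applied one vertex at a time, we may fix a coloring with the following property. At every edge, the number of blocks whose other edges have any prescribed color counts is $1+o(1)$ times its expectation, where we distinguish white, $Y_0$, and all other colors. We may also assume that only $O(J\rho N\Delta)$ blocks have an edge in $X_1\cup\dots\cup X_J$.

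Give each edge $\lambda$ \emph{slots}. The first has the color of the edge and the others are white. Each block of $\mc H_0$ independently selects a uniformly random slot at each of its edges. Call it \emph{spare} if one of its slots is white and the others have color $Y_0$. Call it \emph{regular} if all its slots and at least one of its edges are white, except that a block with only white edges is denied this status with probability $((\sigma-\sigma/\lambda)/(1-\sigma))^{k-1}$, independently. This exception equalizes the degrees. Every white slot lies in expectation in $(1+o(1))d$ regular blocks and $(1+o(1))d'$ spare blocks, where
\[
d=\frac{(1-2\eps)\log N}\lambda\Big(\big(1-\tfrac\sigma\lambda\big)^{k-1}-\big(\sigma-\tfrac\sigma\lambda\big)^{k-1}\Big),\qquad d'=\frac{(1-2\eps)\log N}\lambda\Big(\frac{\sigma_0}\lambda\Big)^{k-1}.
\]
Take $\gamma\ll\nu\ll\sigma_0/\lambda$ as in Lemma~\ref{lem:cover}. For a constant $C_2\ge\lambda$ to be chosen, call an edge \emph{low} if it lies in at most $C_2$ blocks of $\mc H_0$ whose other edges are all white. Deficient edges are low. Call an edge \emph{bad} if it is low, or if one of its white slots lies in fewer than $d'/2$ spare blocks or in a number of regular blocks outside $(1\pm\gamma/2)d$. Binomial tail bounds show that an edge is low with probability at most $N^{-1+3\eps}$, and bad with probability at most $n^{-c}$, where $c>0$ does not depend on $C_2$. Put $C_1=\lceil2r/c\rceil$ and $C_2=k\lambda C_0C_1$.

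Call two edges \emph{close} if they lie in blocks of $\mc H^+$ that share an edge. We claim that with probability $1-o(1)$:
\begin{enumerate}[(i)]
\item there are at most $N^{4\eps}$ low edges, and no two of them are close;
\item every edge is close to at most $C_1$ bad edges;
\item no block of $\mc H^+$ through a low edge has an edge in $X_1\cup\dots\cup X_J$.
\end{enumerate}
The first part of (i) is Markov's inequality. For the rest, note that a given edge lies in $O(\log^jn)$ edge-connected configurations of $j$ blocks of $\mc H^+$ in expectation. Fix such a configuration and some of its edges. Ignore the blocks of the configuration and the blocks containing two of these edges. On the codegree event, this changes each count by $O(1)$. The remaining counts are independent across the chosen edges and satisfy the same tail bounds. So the expected numbers of configurations violating (i), (ii) and (iii) are respectively
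\[
O(N^{-1+6\eps}\log^2n),\qquad O(Nn^{-cC_1}\log^{2C_1+2}n),\qquad O(J\rho N^{3\eps}\log n),
\]
and each is $o(1)$.

We now choose $\mc M$, with each block filling one slot at each of its edges. First, take the first $\lambda$ blocks at each low edge. By (i), these cover no edge more than $\lambda$ times, so they can be assigned distinct slots.

Next, consider in turn each unfilled white slot of a bad edge $f$. Fill it using a block of $\mc H_0$ through $f$ whose other edges are white and lie in no block chosen so far. By (ii), the earlier choices exclude at most $k\lambda C_0C_1=C_2$ candidates. Since $f$ is not low, a candidate remains.

Finally, let $A$ be the set of unfilled white slots and $B$ the set of unfilled slots of color $Y_0$. Consider the hypergraph on $A\cup B$ formed by the unused regular and spare blocks all of whose slots are unfilled. No slot in $A$ belongs to a bad edge, and by (ii) each has lost only $O(1)$ blocks. Lemma~\ref{lem:cover} gives a matching covering $A$, and we add its blocks to $\mc M$.

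All white slots are now filled, so $G$ is a graph with no white edge. It is divisible and has no low edge. Only the blocks chosen at low edges fill slots whose color is neither white nor $Y_0$. By (i) and (iii), $G$ is suitable. Every block of $\mc M$ contains a low edge, contains a white edge, or fills the first slot of an edge of $Y_0$. Hence it is not a clique of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hitting}]
Reveal $\mc H_0$, its arrival times, and the arrival times of all blocks containing a deficient edge. This determines the early blocks. With probability $1-o(1)$, the revealed information is such that the conclusion of Lemma~\ref{lem:first} holds with probability at least $9/10$ over the coloring. Fix such information, and choose $\mc M$ and $G$ as functions of the coloring, taking $G=\emptyset$ when the conclusion fails.

Apply Theorem~\ref{thm:completion} and condition on $\mc E$. We obtain a $(2C\sigma/\Delta)$-spread distribution on sets $\mc D$ of at most $N$ blocks. Every $\mc D$ in its support avoids the deficient edges, and forms a $\lambda$-design together with a disjoint set of early blocks.

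Given the revealed information, the blocks containing no deficient edge lie in $\mc H((1-\eps)p^*)$ independently, each with probability at least $\eps p^*=\eps\log N/\Delta$. Since $\sigma\ll\eps$, Theorem~\ref{thm:FKNP} shows that with probability $1-o(1)$ they include some such $\mc D$. Also with probability $1-o(1)$ we have $\tau>(1-\eps)p^*$. Then $\mc H(\tau)$ contains $\mc D$ and all early blocks, and so it contains a $\lambda$-design.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alon} N. Alon, \emph{On the capacity of digraphs}, European J. Combin. 19 (1998).
\bibitem{BF} J. Beck and T. Fiala, \emph{``Integer-making'' theorems}, Discrete Appl. Math. 3 (1981).
\bibitem{Blo} A. Blokhuis, \emph{On the Sperner capacity of the cyclic triangle}, J. Algebraic Combin. 2 (1993).
\bibitem{CFGLS} A. R. Calderbank, P. Frankl, R. L. Graham, W.-C. W. Li and L. A. Shepp, \emph{The Sperner capacity of linear and nonlinear codes for the cyclic triangle}, J. Algebraic Combin. 2 (1993).
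\bibitem{DKP} M. Delcourt, T. Kelly and L. Postle, \emph{Thresholds for $(n,q,2)$-Steiner systems via refined absorption}, arXiv:2402.17858.
\bibitem{DP1} M. Delcourt and L. Postle, \emph{Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings}, arXiv:2204.08981.
\bibitem{DP2} M. Delcourt and L. Postle, \emph{Refined absorption: a new proof of the Existence Conjecture}, arXiv:2402.17855.
\bibitem{ER} P. Erd\H{o}s and A. R\'enyi, \emph{Probabilistic methods in group theory}, J. Analyse Math. 14 (1965).
\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, \emph{Thresholds versus fractional expectation-thresholds}, Ann. of Math. 194 (2021).
\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, \emph{The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$}, Mem. Amer. Math. Soc. 284 (2023).
\bibitem{HKP} C. Hoffman, M. Kahle and E. Paquette, \emph{The threshold for integer homology in random $d$-complexes}, Discrete Comput. Geom. 57 (2017).
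\bibitem{JP} V. Jain and H. T. Pham, \emph{Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings}, arXiv:2212.06109.
\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, \emph{Factors in random graphs}, Random Structures Algorithms 33 (2008).
\bibitem{Kahn96} J. Kahn, \emph{A linear programming perspective on the Frankl--R\"odl--Pippenger theorem}, Random Structures Algorithms 8 (1996).
\bibitem{Kahn22} J. Kahn, \emph{Hitting times for Shamir's problem}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem{Kahn23} J. Kahn, \emph{Asymptotics for Shamir's problem}, Adv. Math. 422 (2023).
\bibitem{KKKMO} D. Y. Kang, T. Kelly, D. K\"uhn, A. Methuku and D. Osthus, \emph{Thresholds for Latin squares and Steiner triple systems: bounds within a logarithmic factor}, Trans. Amer. Math. Soc. 376 (2023); arXiv:2206.14472.
\bibitem{K1} P. Keevash, \emph{The existence of designs}, arXiv:1401.3665.
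\bibitem{K2} P. Keevash, \emph{The existence of designs II}, arXiv:1802.05900.
\bibitem{K3} P. Keevash, \emph{Coloured and directed designs}, arXiv:1807.05770.
\bibitem{K4} P. Keevash, \emph{The optimal edge-colouring threshold}, arXiv:2212.04397.
\bibitem{K5} P. Keevash, \emph{A short proof of the existence of designs}, arXiv:2411.18291.
\bibitem{Mar} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory 32 (1986).
\bibitem{PP} J. Park and H. T. Pham, \emph{A proof of the Kahn--Kalai conjecture}, J. Amer. Math. Soc. 37 (2024).
\bibitem{Pos} L. Postle, \emph{Refined absorption: a new proof of the Existence Conjecture and its applications to extremal and probabilistic design theory}, arXiv:2510.19978.
\bibitem{SSS} A. Sah, M. Sawhney and M. Simkin, \emph{Threshold for Steiner triple systems}, arXiv:2204.03964.
\bibitem{Sim} M. Simkin, \emph{$(n,k,k-1)$-Steiner systems in random hypergraphs}, arXiv:1711.01975.
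\end{thebibliography}
\end{document}
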